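\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\uU}{\mathcal U}
\newcommand{\gG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\area}{\operatorname{area}}

\title{\textbf{Stable jumps of the classical symplectic capacities\\ in dimension four}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cieliebak, Hofer, Latschev and Schlenk asked whether symplectic capacities are continuous along smooth families of smoothly bounded domains. We prove that the Gromov width, the Hofer--Zehnder capacity, the displacement energy and the cylindrical capacity are all discontinuous, already along families of balls in $\RR^4$. Each of them can jump by a factor as close to 2 as one likes. The jump survives every $C^\infty$-small perturbation of the family. As a corollary, it occurs for the sublevel sets of polynomials.
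\end{abstract}

\section{Introduction}

Our aim is to show that the classical symplectic capacities of a domain in $\RR^4$ can jump while its boundary moves by a smooth isotopy. Whether capacities are continuous along such families is Problem 7 in the survey of Cieliebak--Hofer--Latschev--Schlenk \cite[\S3.4]{CHLS}. As explained there, continuity holds at a boundary of restricted contact type. On the other hand, the Hofer--Zehnder capacity fails to be Lipschitz at a boundary without closed characteristics, and in an example of Ginzburg (outside Euclidean space) it is no better than $\frac12$-H\"older. Zehmisch and Ziltener \cite{ZZ} gave the first negative answer to the problem, together with further examples due to Latschev. Their capacities measure embeddings of spheres and of spherical shells, and their domains are shells, or lie in $\CC P^n$ or in a blow-up. These examples leave the problem open for the Gromov width, the Hofer--Zehnder capacity, the displacement energy and the cylindrical capacity. We settle it for all four.

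We write $\RR^4=\CC\times\CC$, with coordinates $(z,w)$ and the standard symplectic form $\omega$. The open disc of area $a$ centered at $0\in\CC$ is $D(a)$, and
$$B(a):=\{\pi|z|^2+\pi|w|^2<a\},\qquad Z(a):=\CC\times D(a).$$
Given a closed round ball $\BB\subset\RR^4$ and $\delta>0$, we say that $G\in C^\infty(\BB)$ \textit{defines a family of balls} if every $s\in[-\delta,\delta]$ is a regular value of $G$, and $\{G\le s\}$ lies in the interior of $\BB$ and is diffeomorphic to the closed 4-ball. The displacement energy is denoted by $e$. Our main result is the following.

\begin{theorem}
\label{thm:main}
For every $\e>0$ there are $\BB$, $\delta$ and a nonempty open set $\uU\subset C^\infty(\BB)$ with the following property. Each $G\in\uU$ defines a family of balls, and has a level $s_0\in(-\delta,\delta)$ such that

\smallskip
(i) for $s\le s_0$, the domain $\{G<s\}$ has displacement energy at most $1+\e$;

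(ii) for $s>s_0$, the domain $\{G<s\}$ contains the image of $B(2-\e)$ under a symplectomorphism of $\RR^4$.
\end{theorem}

Let $c$ be a normalized capacity with $c\le e$ on bounded open sets. Then $s\mapsto c(\{G<s\})$ jumps at $s_0$ from at most $1+\e$ to at least $2-\e$. This applies to the Gromov width, to the Hofer--Zehnder capacity and to $e$ itself (see Section~\ref{sec:capacities}). Since $\uU$ is open, no genericity assumption on the family restores continuity. The cylindrical capacity is not covered by this argument, and it is treated in Theorem~\ref{thm:cyl}.

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:cyl} use different families. Together they concern the smallest and the largest normalized capacity, but they do not show that every normalized capacity on $\RR^4$ is discontinuous. We leave that question open.
\end{remark}

\subsection{Plan of the paper}

Sections~\ref{sec:cylintro} and~\ref{sec:poly} give the result for the cylindrical capacity and the application to polynomials. Section~\ref{sec:review} reviews the capacities and the facts about area-preserving maps that we use.

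Section~\ref{sec:gates} constructs circle-invariant balls whose boundaries contain two hyperbolic closed characteristics, which we call gates. It then reduces every nearby family to this model. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Section~\ref{sec:cyl} proves Theorem~\ref{thm:cyl}, each by a suitable placement of the gates. The appendix describes the mechanism informally.

Two ideas come from earlier work. Passing a ball through a thin neck is the first step of the symplectic folding of Lalonde--McDuff \cite{LM}. A pair of oppositely oriented closed characteristics can pin a Lagrangian torus to a hypersurface, as Paternain--Polterovich--Siburg showed in $T^*T^2$ \cite{PPS}. The underlying contrast between Lagrangian surfaces and nearby non-Lagrangian ones goes back to Laudenbach--Sikorav \cite{LS} and Polterovich \cite{Pol}.

\subsection{The cylindrical capacity}
\label{sec:cylintro}

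The cylindrical capacity of $U\subset\RR^4$ is the infimum of those $a$ for which $U$ embeds symplectically into $Z(a)$. Some authors require the embedding to extend to a symplectomorphism of $\RR^4$. The next statement gives a jump for both conventions.

\begin{theorem}
\label{thm:cyl}
For every $\e>0$ there are $\BB$, $\delta$ and a nonempty open set $\uU\subset C^\infty(\BB)$ with the following property. Each $G\in\uU$ defines a family of balls, and has a level $s_0\in(-\delta,\delta)$ such that

\smallskip
(i) for $s<s_0$, a symplectomorphism of $\RR^4$ maps $\{G\le s\}$ into $Z(\frac12+\e)$;

(ii) for $s>s_0$, the domain $\{G<s\}$ has no symplectic embedding into $Z(1-\e)$.
\end{theorem}

\subsection{Polynomial Hamiltonians}
\label{sec:poly}

Openness of $\uU$ shows that the jumps are not caused by infinitely flat behavior of the boundary.

\begin{cor}
Theorems~\ref{thm:main} and~\ref{thm:cyl} each hold for some proper polynomial $G:\RR^4\to\RR$, with sublevel sets taken in all of $\RR^4$.
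\end{cor}

\begin{proof}
In our construction $\BB$ is centered at the origin. Let $R$ be its radius. Extend an element of $\uU$ to a smooth function on $\RR^4$ which exceeds $\delta$ outside $\BB$. Approximate it by a polynomial $p$ such that $p|_\BB\in\uU$ and $p>\delta$ on $\{R\le|x|\le3R\}$. For large $N$, the polynomial $p+(|x|/2R)^{2N}$ is proper, restricts to an element of $\uU$, and exceeds $\delta$ outside $\BB$.
\end{proof}

\section{Review of capacities and planar isotopies}
\label{sec:review}

This section fixes conventions and collects the known results that we need. Put
$$I:=\pi|z|^2,\qquad\theta:=\tfrac1{2\pi}\arg z\in\RR/\ZZ,\qquad w=u+iv,$$
so that $\omega=dI\wedge d\theta+du\wedge dv$ away from $z=0$. Hamiltonian vector fields are defined by $\iota_{X_H}\omega=-dH$. Thus $X_I=\partial_\theta$ and $X_u=\partial_v$. The \textit{action} of a loop is the integral over it of a primitive $\lambda$ of $\omega$. For $K\subset\RR\times\CC$ we write
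$$\widehat K:=\{(z,w)\;|\;(\pi|z|^2,w)\in K\},\qquad K_I:=\{w\;|\;(I,w)\in K\},$$
and call $K_I$ a \textit{slice} of $K$.

\subsection{Capacities}
\label{sec:capacities}

A \textit{normalized capacity} is a function $c$ on open subsets of $\RR^4$ which is monotone under inclusion, is invariant under symplectomorphisms of $\RR^4$, and satisfies $c(rU)=r^2c(U)$ and $c(B(a))=c(Z(a))=a$. The \textit{Gromov width} $c_G(U)$ is the supremum of those $a$ for which $B(a)$ embeds symplectically into $U$. It is normalized by the non-squeezing theorem \cite{Gromov}. For the Hofer--Zehnder capacity $c_{HZ}$ we refer to \cite{HZ}.

The \textit{displacement energy} $e(U)$ of a bounded set $U$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over compactly supported Hamiltonians whose time-one map $\Psi$ satisfies $\Psi(U)\cap U=\varnothing$.

\begin{theorem}[\cite{Hofer,HZ}]
Every bounded open set $U\subset\RR^4$ satisfies $c_G(U)\le c_{HZ}(U)\le e(U)$.
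\end{theorem}

\begin{theorem}[Sikorav \cite{Sikorav}]
\label{thm:Sikorav}
Let $L\subset Z(a)$ be a closed embedded Lagrangian surface. If the actions of the loops in $L$ form the group $A\ZZ$ with $A>0$, then $A\le a$.
\end{theorem}

\subsection{Discs in the plane}

Let $\gG$ be the group of compactly supported area-preserving diffeomorphisms of $\CC$. The following consequence of the theorems of Moser \cite{Moser} and Smale \cite{Smale} is standard.

\begin{lemma}
\label{lem:disc}
Let $E\subset\CC$ be a smoothly embedded closed disc, and let $U\subset\CC$ be a connected open set with $\area(U)>\area(E)$. Then $\{\psi\in\gG\;|\;\psi(E)\subset U\}$ is nonempty, and any two of its elements are joined by a smooth path in it.
\end{lemma}

\begin{proof}
The set $U$ contains a smooth closed disc with the same area as $E$, and by Moser's theorem some element of $\gG$ maps $E$ onto that disc.

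Now let $\psi_0,\psi_1\in\gG$ map $E$ into $U$. Since $U$ is connected, there is a compactly supported isotopy of $U$ whose time-one map $h$ satisfies $h\circ\psi_0=\psi_1$ near $E$. Moser's argument on the connected surface $U-\psi_0(E)$ makes $h$ area-preserving, without changing it near $\psi_0(E)$. The same argument on $U$, with a parameter, then makes the whole isotopy area-preserving. So we may assume that $\psi_0=\psi_1$ near $E$.

In that case $\psi_0^{-1}\psi_1$ is supported in an annulus surrounding $E$. By the theorems of Smale and Moser it is isotopic in $\gG$, relative to $E$, to a power of the Dehn twist about $\partial E$. Rotating $E$ undoes this twist through elements of $\gG$ that preserve $E$.
\end{proof}

\subsection{Moving the slices}

Each slice of a circle-invariant set can be moved by its own area-preserving map.

\begin{lemma}
\label{lem:lift}
For every smooth family $\{\psi_I\}_{I\in\RR}$ in $\gG$ there is a symplectomorphism of $\RR^4$ which preserves $I$ and induces the map $(I,w)\mapsto(I,\psi_I(w))$.
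\end{lemma}

\begin{proof}
Write $\partial_I\psi_I=X_{k_I}\circ\psi_I$ with $k_I$ compactly supported, and put $m(I,w):=k_I(\psi_I(w))$. The diffeomorphism
$$(z,w)\mapsto\big(e^{2\pi i\,m(I,w)}z,\;\psi_I(w)\big)$$
pulls $dI\wedge d\theta$ back to $dI\wedge d\theta+dI\wedge dm$, and pulls $du\wedge dv$ back to $du\wedge dv-dI\wedge dm$.
\end{proof}

\section{Balls with two gates}
\label{sec:gates}

Both examples are built from a region between two graphs, where the upper graph and the lower graph each have a saddle at height 1.

\begin{definition}
\label{def:gated}
Let $\Omega\subset\CC$ be a smoothly embedded closed disc, let $w_+\ne w_-$ be interior points of $\Omega$, and let $g_\pm$ be bounded smooth functions on $\CC$. The set
$$Y:=\{(I,w)\;|\;w\in\Omega,\;\;g_-(w)\le I\le g_+(w)\}$$
is a \textit{gated solid} if the following conditions hold:

\smallskip
(G1) $g_-<g_+$ and $g_+>0$ on $\Omega$;

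(G2) $\Omega\cap\{g_-=0\}$ is a single arc, along which $dg_-\ne0$, and which is transverse to $\partial\Omega$;

(G3) $g_\pm=1\mp q_\pm$ near $w_\pm$, where $q_\pm$ has a nondegenerate saddle at $w_\pm$ and $q_\pm(w_\pm)=0$.

\smallskip\noindent
The points $p_\pm:=(1,w_\pm)$ are its \textit{gates}, and $\Gamma_\pm\subset\RR^4$ are the circles lying over them.
\end{definition}

Let $d$ be the Euclidean distance from $\{p_+,p_-\}$ in $\RR\times\CC$. We also regard $d$ as a function on $\RR^4$.

\begin{prop}
\label{prop:gates}
Let $Y$ be a gated solid, and let $K$ be a compact set such that $K-\{p_\pm\}$ lies in the interior of $Y$. There is a smooth proper function $f$ on $\RR\times\CC$ such that $f$ and $F(z,w):=f(\pi|z|^2,w)$ have the following properties.

\smallskip
(a) $\{f\le0\}\subset Y$, and $f<0$ on $K-\{p_\pm\}$.

(b) $f=\pm(I-1)+q_\pm(w)$ near $p_\pm$.

(c) Zero is a regular value of $F$, and $\{F\le0\}$ is diffeomorphic to the closed 4-ball.

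(d) Let $\BB$ be a closed round ball about the origin whose interior contains $\{F\le1\}$, and let $\delta>0$ be small. Given $\kappa>0$, put
$$X^-_\kappa:=\{F\le-\kappa d^2\},\qquad X^+_\kappa:=\{F<\kappa d^2\}\cap\{F\le1\}.$$
Then $F|_\BB$ has an open neighborhood $\uU\subset C^\infty(\BB)$ as follows. Each $G\in\uU$ defines a family of balls, and there are $s_0\in(-\delta,\delta)$, a number $A$ with $|A-1|<\kappa$, and a symplectomorphism $\Phi$ of $\RR^4$, such that $\Theta:=\sqrt A\,\Phi$ satisfies
\begin{equation}
\label{eqn:sandwich}
\Theta(X^-_\kappa)\subset\{G\le s_0\},\qquad\{G<s_0\}\subset\Theta(X^+_\kappa).
\end{equation}
\end{prop}

The point of (d) is that the error $\kappa d^2$ vanishes to second order at the gates. The proof occupies the next two subsections.

\subsection{Rounding the solid}

\begin{proof}[Proof of (a), (b) and (c)]
Choose a smooth proper function $\rho$ on $\CC$ with $\Omega=\{\rho\le0\}$ and $d\rho\ne0$ on $\partial\Omega$. Let $M(t_1,t_2,t_3)$ be the convolution of $\max(t_1,t_2,t_3)$ with a product of even probability densities that are smooth and supported in $[-\tau,\tau]$. Then
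$$\max\le M\le\max+\tau,\qquad\partial_jM\ge0,\qquad\textstyle\sum_j\partial_jM=1.$$
Moreover $\partial_jM=0$ where $t_j<\max-2\tau$, and $M=t_j$ where $t_j$ exceeds both other arguments by $2\tau$. Define
$$f:=M\big(I-g_+(w),\;g_-(w)-I,\;\rho(w)\big).$$
This function is proper, and $\{f\le0\}\subset Y$. At each gate one argument vanishes and the other two are negative. So (b) holds on fixed neighborhoods of the gates for all small $\tau$. On the part of $K$ outside these neighborhoods the three arguments have a negative upper bound, so (a) holds for small $\tau$.

At a zero of $f$, the differential $df$ is a convex combination of the differentials of those arguments that are at least $-3\tau$. By (G1), the first two arguments do not both occur when $\tau$ is small. If one of them has positive weight then $\partial_If\ne0$, and otherwise $df=d\rho\ne0$. At a zero with $I=0$ the first argument does not occur, again by (G1). There the $w$-derivative of $f$ is a convex combination of $dg_-$ and $d\rho$, which is nonzero for small $\tau$ by (G2). Hence $\{f=0\}$ is a regular level, transverse to the plane $\{I=0\}$. It follows that zero is a regular value of $F$.

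The set $\{f\le0,\,I\ge0\}$ is obtained by rounding corners of
$$\{(I,w)\;|\;w\in\Omega,\;\;\max(g_-(w),0)\le I\le g_+(w)\}.$$
By (G1) and (G2) it is a 3-ball which meets the plane $\{I=0\}$ in a disc. As a manifold with corners it is therefore diffeomorphic to $\{I\ge0,\;I+\pi|w|^2\le1\}$, by a map which preserves the face $\{I=0\}$. Such a map has the form $(I,w)\mapsto(\mu I,w')$ with $\mu$ smooth and positive. It lifts to the diffeomorphism $(z,w)\mapsto(\sqrt\mu\,z,w')$ from $\{F\le0\}$ onto the closure of $B(1)$.
\end{proof}

\subsection{Matching the actions of the gates}

\begin{proof}[Proof of (d)]
Choose $\delta<\frac12$ so that $[-2\delta,2\delta]$ consists of regular values of $F$. Then every $G$ sufficiently close to $F$ defines a family of balls. In what follows, ``close'' and ``small'' refer to quantities which tend to zero, with all their derivatives, as $G\to F$ in $C^\infty(\BB)$.

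\textit{Step 1: the level $s_0$.} By (b), the flow of $F$ near $\Gamma_\pm$ is
$$\dot\theta=\pm1,\qquad\dot I=0,\qquad\dot w=X_{q_\pm}(w).$$
So for $s$ in a fixed interval about zero, the circle $\{I=1\pm s,\;w=w_\pm\}$ is a closed orbit in $\{F=s\}$. It is hyperbolic by (G3). When oriented by increasing $\theta$, it has action $1\pm s$.

The implicit function theorem, applied to the return maps, gives nearby closed orbits in $\{G=s\}$ which depend smoothly on $s$. Orient them in the same way. Their actions $A_\pm(s)$ are close to $1\pm s$. Hence there is a small $s_0$ with $A_+(s_0)=A_-(s_0)$, and this common value $A$ is close to 1.

The function $G_1(x):=G(\sqrt A\,x)-s_0$ is close to $F$ on a fixed neighborhood of $\{F\le1\}$. Its zero level contains two closed orbits $\gamma_\pm$ of action exactly 1. Parametrize $\Gamma_\pm$ by $\theta\in\RR/\ZZ$. Parametrize $\gamma_\pm$ by $\RR/\ZZ$ so that it is close to $\Gamma_\pm$ and
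\begin{equation}
\label{eqn:param}
\dot\gamma_\pm=\pm T_\pm X_{G_1},
\end{equation}
where the period $T_\pm$ is close to 1.

\textit{Step 2: the map $\Phi$.} We claim that there is a Hamiltonian diffeomorphism $\Phi$, close to the identity, with $\Phi\circ\Gamma_\pm=\gamma_\pm$ as parametrized loops. We work near one of the two circles and drop the sign.

Interpolate linearly from $\Gamma$ to $\gamma$ in the coordinates $(\theta,I,w)$. Then translate each intermediate loop in the $I$ direction by the constant which makes its action equal to 1. This gives embedded loops $\gamma^t$, close to $\Gamma$, with $\gamma^0=\Gamma$ and $\gamma^1=\gamma$. Since the action is constant, the covector field $\omega(\partial_t\gamma^t,\cdot)$ along $\gamma^t$ has integral zero over $\gamma^t$. It therefore agrees, at the points of $\gamma^t$, with $-dH_t$ for a small function $H_t$ supported in a fixed neighborhood of $\Gamma$. (Define $H_t$ on the loop by integration, extend it affinely in the normal directions, and cut off.) The flow of $H_t$ carries $\Gamma$ to $\gamma^t$, which proves the claim.

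\textit{Step 3: the inclusions.} The function $\widetilde G:=G_1\circ\Phi=G\circ\Theta-s_0$ is close to $F$ and vanishes on $\Gamma_\pm$. By~\eqref{eqn:param} we have $T_\pm X_{\widetilde G}=X_F$ along $\Gamma_\pm$, and so $T_\pm\,d\widetilde G=dF$ there. Thus $T_\pm\widetilde G-F$ is a small function which vanishes along $\Gamma_\pm$ together with its differential. For $G$ close enough to $F$, Taylor's theorem gives
$$|T_\pm\widetilde G-F|\le\kappa d^2$$
on a fixed neighborhood of $\Gamma_\pm$. On the rest of $\{F\le1\}$ the function $d$ has a positive lower bound, so $|\widetilde G-F|\le\kappa d^2$ there. Consequently, on $\{F\le1\}$,
$$F\le-\kappa d^2\;\Longrightarrow\;\widetilde G\le0,\qquad\qquad\widetilde G<0\;\Longrightarrow\;F<\kappa d^2.$$
Finally $\{G\le s_0\}\subset\Theta(\{F\le1\})$ for $G$ close to $F$. This proves~\eqref{eqn:sandwich}.
\end{proof}

\section{Gromov width against displacement energy}
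\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We first describe the gated solid, then embed a large ball into each neighborhood of it, and then displace its interior cheaply.

\subsection{A V-shaped solid}

Fix $0<\eta<\frac1{100}$. In the $w$-plane consider the two arms and the two rectangles
$$V_\pm:=\{v=\pm u,\;0\le u\le10\},\qquad P_+:=[10,11]\times[9,11],\qquad P_-:=[10,11]\times[-\tfrac{21}2,-\tfrac{19}2].$$
Note that $\area(P_+)=2$ and $\area(P_-)=1$. Put $S_\pm:=V_\pm\cup P_\pm$ and $S:=S_+\cup S_-$. The sets $S_+$ and $S_-$ meet only at the origin.

Let $w_\pm:=\eta\pm i\eta\in V_\pm$. For $\xi\in\CC$, let $\alpha(\xi)$ and $\beta(\xi)$ be its components in the orthonormal basis $(1+i)/\sqrt2$, $(1-i)/\sqrt2$. Define
\begin{equation}
\label{eqn:q}
q_+(w_++\xi):=2\beta^2-\alpha^2,\qquad q_-(w_-+\xi):=2\alpha^2-\beta^2.
\end{equation}
Then $q_\pm=-|\xi|^2$ along $V_\pm$, while $q_+(w_++\xi)+q_-(w_-+\xi)=|\xi|^2$.

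Choose bounded smooth functions $g_\pm$ which equal $1\mp q_\pm$ near $w_\pm$ and satisfy the following conditions:
\begin{itemize}
\item $g_+>1$ on $S_+-\{w_+\}$, and $g_+>2$ on $S_-$, and $g_+<1+\eta$ on $S_+\cap\{u\ge6\}$;
\item $g_-<0$ on $S_+$, and $g_-<1$ on $S_--\{w_-\}$;
\item $g_-$ has exactly one zero on $S$, which lies on $V_-$ between $0$ and $w_-$, and its derivative along $V_-$ is nonzero there.
\end{itemize}
For example, on the way from $P_+$ to $P_-$ the function $g_+$ can start at $1+\frac\eta2$, dip to 1 at $w_+$, and rise to 3 before the origin. The function $g_-$ can equal $-1$ until the origin, rise to 1 at $w_-$, and then fall to $\frac12$.

Let $\Omega$ be a smooth closed disc which contains $S$ in its interior and lies within distance $\nu$ of $S$. Near the zero of $g_-$ on $S$, take it to be a strip parallel to $V_-$. Choose $\nu<\eta/2$ so small that (G1) and (G2) hold, that $g_\pm=1\mp q_\pm$ within distance $3\nu$ of $w_\pm$, and that
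\begin{equation}
\label{eqn:low}
g_+<1+\eta\quad\text{on }\Omega\cap\{u\ge7,\;v>0\}.
\end{equation}
We obtain a gated solid $Y$. Apply Proposition~\ref{prop:gates} to it, with
$$K:=\big([0,1]\times S_+\big)\cup\big([1,2]\times S_-\big).$$
Near either gate, (b) and~\eqref{eqn:q} give $f=-|I-1|-|\xi|^2\le-d^2$ on $K$. Elsewhere on $K$ the function $f$ is negative. Hence
\begin{equation}
\label{eqn:Kinside}
\widehat K\subset X^-_\kappa\quad\text{for all small }\kappa.
\end{equation}

\subsection{Passing a ball through the gates}

\begin{prop}
\label{prop:ball}
Every neighborhood of $\widehat K$ contains the image of $B(2)$ under a symplectomorphism of $\RR^4$.
\end{prop}

\begin{proof}
By compactness, the given neighborhood contains $\widehat N$, where
$$N:=\big([0,1+\sigma]\times O_+\big)\cup\big([1-\sigma,2]\times O_-\big)$$
for some $0<\sigma<1$ and some connected open sets $O_\pm\supset S_\pm$. We have $\area(O_+)>2$, and after decreasing $\sigma$ we have $\area(O_-)>1+\sigma$. Lemma~\ref{lem:disc} provides $\psi_\pm\in\gG$ with
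$$\psi_+\big(\overline{D(2)}\big)\subset O_+,\qquad\psi_-\big(\overline{D(1+\sigma)}\big)\subset O_-.$$
Both maps send $\overline{D(1+\sigma)}$ into $O_+\cup O_-$, which is connected. By the same lemma they are joined by a path of maps with this property. Let $\psi_I$ equal $\psi_+$ for $I\le1-\sigma$, run through this path for $1-\sigma\le I\le1+\sigma$, and equal $\psi_-$ for $I\ge1+\sigma$.

The slice of $B(2)$ at height $I\in[0,2)$ is $D(2-I)$, and $\psi_I$ maps it into $N_I$. Now apply Lemma~\ref{lem:lift}.
\end{proof}

\subsection{Displacing the interior}

\begin{prop}
\label{prop:displace}
For all small $\kappa$ we have $e(X^+_\kappa)\le1+30\eta$.
\end{prop}

We use a Hamiltonian which displaces the closed ball $X:=\{F\le0\}$ except along one circle. The proof of the following lemma is given after that of the proposition.

\begin{lemma}
\label{lem:touch}
There is a compactly supported function $H$ on $\RR^4$, with $0\le H\le1+30\eta$, whose time-one map $\Psi$ equals $(z,w)\mapsto(z,w+2i\eta)$ near $\Gamma_-$ and satisfies $X\cap\Psi(X)=\Gamma_+$.
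\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:displace}]
We show that $\Psi$ displaces $X^+_\kappa$. Suppose that $x\in X^+_\kappa\cap\Psi(X^+_\kappa)$. As $\kappa\to0$, the set $X^+_\kappa$ shrinks into any given neighborhood of $X$. So for small $\kappa$ the point $x$ lies in any given neighborhood of $\Gamma_+$. We may therefore assume that $x$ lies over $(I,w_++\xi)$, that $\Psi^{-1}(x)$ lies over $(I,w_-+\xi)$, and that formula (b) holds at both points. They have the same value of $d^2=(I-1)^2+|\xi|^2\le1$, and
$$(I-1)+q_+(w_++\xi)<\kappa d^2,\qquad-(I-1)+q_-(w_-+\xi)<\kappa d^2.$$
Adding these inequalities gives $|\xi|^2<2\kappa d^2$. Since $q_\pm\ge-|\xi|^2$, they also give $|I-1|<3\kappa d^2$. Hence
$$d^2<9\kappa^2d^4+2\kappa d^2,$$
which is impossible for $\kappa\le\frac1{10}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:touch}]
Choose the following smooth functions:
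\begin{itemize}
\item a compactly supported $b(z)$ with $0\le b\le1+2\eta$, whose time-one map displaces $\overline{D(1+\eta)}$;\footnote{In suitable area-preserving coordinates the disc lies in the rectangle $(0,1+2\eta)\times(0,1)$. Take a cutoff of the first coordinate.}
\item a nondecreasing $\chi(u)$ which equals 0 for $u\le7$ and equals 1 for $u\ge9$;
\item $h(u)$ which vanishes for $u\le7$, such that $0\le h'\le1$, and $h'=1$ on $[10-\eta,11+\eta]$, and $h'=0$ outside $[10-2\eta,11+2\eta]$;
\item $\zeta(v)\in[0,1]$ which equals 0 for $v\le-1$ and equals 1 for $v\ge1$.
\end{itemize}
Define
$$H_0:=2\eta(u+1)+\zeta(v)\,\chi(u)\,b(z)+(1-\zeta(v))\,h(u).$$
Then $0\le H_0\le1+30\eta$ on $\{-1\le u\le12\}$. We will see that $u$ is constant along the trajectories of $H_0$ that start in $X$. Let $H$ be the product of $H_0$ with a compactly supported cutoff function, which vanishes outside $\{-1<u<12\}$ and equals 1 near these trajectories for times in $[0,1]$.

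Let $(z,w)\in X$, so that $(I,w)\in Y$. If $u\ge7$ then $|v|\ge6$, so there are three cases. In each we determine whether $\Psi(z,w)\in X$.

\textit{Case 1: $u\le7$.} Here $\Psi(z,w)=(z,w+2i\eta)$. Suppose that this point lies in $X$, and put $v':=v+2\eta$. Both $w$ and $w+2i\eta$ are within distance $\nu$ of $V_+\cup V_-$, so
$$\big||v|-u\big|\le2\nu,\qquad\big||v'|-u\big|\le2\nu.$$
As $2\eta>4\nu$, this forces $v<0<v'$, and then $|u-\eta|\le2\nu$ and $|v+\eta|\le2\nu$. Thus $w=w_-+\xi$ and $w+2i\eta=w_++\xi$ with $|\xi|\le3\nu$. The definition of $Y$ now gives
$$1+q_-(w_-+\xi)\le I\le1-q_+(w_++\xi).$$
By~\eqref{eqn:q} we get $\xi=0$ and $I=1$, that is, $(z,w)\in\Gamma_-$. Conversely $\Psi(\Gamma_-)=\Gamma_+$.

\textit{Case 2: $u\ge7$ and $v\ge6$.} Here $\zeta=1$. The quantities $u$ and $b(z)$ are conserved, $z$ follows the flow of $b$ for time $\chi(u)$, and $v$ increases by
$$2\eta+\chi'(u)b(z)\ge2\eta.$$
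If $u\le9$, then the points of $\Omega$ with this value of $u$ and with $v>0$ lie in an interval of length $4\nu<2\eta$. So the image is not in $X$. If $u\ge9$, then $z\in D(1+\eta)$ by~\eqref{eqn:low}, and $z$ is moved out of that disc. By~\eqref{eqn:low} again, the image is not in $X$.

\textit{Case 3: $u\ge7$ and $v\le-6$.} Here $\zeta=0$. The coordinates $z$ and $u$ are conserved, and $v$ increases by $2\eta+h'(u)$, so it stays below $-4$. Consider the points of $\Omega$ with this value of $u$ and with $v<0$. If $u<10-\nu$, they lie in an interval of length $4\nu<2\eta$. Otherwise they lie in an interval of length $1+2\nu$, while the increase is $1+2\eta$. In both cases the image is not in $X$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eta$ with $30\eta<\e$. Then choose $\kappa$ so small that~\eqref{eqn:Kinside} and Proposition~\ref{prop:displace} apply, and that
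$$(1+\kappa)(1+30\eta)\le1+\e,\qquad2(1-\kappa)\ge2-\e.$$
Take $\BB$, $\delta$ and $\uU$ from Proposition~\ref{prop:gates}(d), and let $G\in\uU$. The map $\Theta$ multiplies $\omega$ by $A$.

For $s\le s_0$, the second inclusion in~\eqref{eqn:sandwich} gives
$$e(\{G<s\})\le A\cdot e(X^+_\kappa)\le1+\e.$$
For $s>s_0$, the first inclusion and~\eqref{eqn:Kinside} show that $\Theta^{-1}(\{G<s\})$ is a neighborhood of $\widehat K$. By Proposition~\ref{prop:ball} and rescaling, $\{G<s\}$ contains the image of $B(2A)$ under a symplectomorphism of $\RR^4$. Since $2A\ge2-\e$, the proof is complete.
\end{proof}

\section{Squeezing against a Lagrangian torus}
\label{sec:cyl}

It remains to prove Theorem~\ref{thm:cyl}. This time it is the complement of the solid that passes through the gates.

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
Fix $0<\eta<\frac1{100}$. Let $\Omega:=\overline{D(1+\eta)}$ and $\Lambda:=\partial D(1)$, and put
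$$w_\pm:=\pm i/\sqrt\pi\in\Lambda,\qquad q_\pm:=(\pi|w|^2-1)^2-u^2.$$
Define two closed sets, each consisting of nearly half a disc and a ray:
$$R_\pm:=\big\{w\in\overline{D(1-\eta)}\;\big|\;\pm v\ge\eta\big\}\cup\{u=0,\;\pm v\ge\eta\}.$$
They are disjoint, and $R_\pm\cap\Lambda=\{w_\pm\}$. Near $w_\pm$ there is a constant $c>0$ such that
\begin{equation}
\label{eqn:signs}
q_\pm\le-c|w-w_\pm|^2\;\text{ on }\Lambda,\qquad q_\pm\ge c|w-w_\pm|^2\;\text{ on }R_\pm.
\end{equation}
Using a partition of unity, choose bounded smooth functions $g_\pm$ which equal $1\mp q_\pm$ near $w_\pm$ and satisfy the following conditions on $\Omega$:
\begin{itemize}
\item $g_+$ is positive, equals 3 where $v\le0$, exceeds 1 on $\Lambda-\{w_+\}$, and is less than 1 on $R_+-\{w_+\}$;
\item $g_-$ is less than 2, has the sign of $-v$, equals $-v$ near $\{v=0\}$, is less than 1 on $\Lambda-\{w_-\}$, and exceeds 1 on $R_--\{w_-\}$.
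\end{itemize}
These data define a gated solid $Y$. Apply Proposition~\ref{prop:gates} with $K:=\{1\}\times\Lambda$. The closed set
$$K':=\big([0,\infty)\times(\CC-D(1+2\eta))\big)\cup\big([1,\infty)\times R_+\big)\cup\big([0,1]\times R_-\big)$$
meets $Y$ only at the gates, so $f>0$ on $K'-\{p_\pm\}$. Near the gates, (b) and~\eqref{eqn:signs} show that $f$ is bounded above by a negative multiple of $d^2$ on $K$, and below by a positive multiple of $d^2$ on $K'$. By compactness, for all small $\kappa$ we have
\begin{equation}
\label{eqn:two}
\widehat K\subset X^-_\kappa,\qquad\widehat{K'}\cap X^+_\kappa=\varnothing.
\end{equation}
Choose $\eta$ and then $\kappa<\e$ so that~\eqref{eqn:two} holds and $(1+\kappa)(\frac12+4\eta)\le\frac12+\e$. Take $\BB$, $\delta$ and $\uU$ from Proposition~\ref{prop:gates}(d), and let $G\in\uU$.

\textit{Step 1: the levels $s<s_0$.} Let $M$ be the projection of $\Theta^{-1}(\{G\le s\})$ to $[0,\infty)\times\CC$. It is compact, and it is disjoint from $K'$ by~\eqref{eqn:sandwich} and~\eqref{eqn:two}. Put
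$$U_\pm:=D(1+2\eta)-R_\pm,\qquad U_0:=U_+\cap U_-.$$
Each of these three sets is diffeomorphic to an open disc, and $\area(U_\pm)\le a:=\frac12+4\eta$. We have $M_I\subset U_-$ for $I\le1$ and $M_I\subset U_+$ for $I\ge1$. In particular $M_1\subset U_0$.

Choose a smooth closed disc $E_0\subset U_0$ whose interior contains $M_1$. By compactness there is $\sigma>0$ such that $M_I\subset E_0$ for $|I-1|\le\sigma$. Choose smooth closed discs $E_\pm\subset U_\pm$ which contain $E_0$ and all the slices $M_I$ with $\pm(I-1)\ge0$. Lemma~\ref{lem:disc} provides $\psi_\pm\in\gG$ with $\psi_\pm(E_\pm)\subset D(a)$. It also provides a path from $\psi_-$ to $\psi_+$ through maps which send $E_0$ into $D(a)$. Let $\psi_I$ equal $\psi_-$ for $I\le1-\sigma$, run through this path for $|I-1|\le\sigma$, and equal $\psi_+$ for $I\ge1+\sigma$.

Then $\psi_I(M_I)\subset D(a)$ for every $I$. By Lemma~\ref{lem:lift}, a symplectomorphism of $\RR^4$ maps $\widehat M$ into $Z(a)$. After rescaling, a symplectomorphism maps $\{G\le s\}$ into $Z(Aa)\subset Z(\frac12+\e)$.

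\textit{Step 2: the levels $s>s_0$.} The set $\widehat K=\partial D(1)\times\partial D(1)$ is a Lagrangian torus whose actions form the group $\ZZ$. By~\eqref{eqn:sandwich} and~\eqref{eqn:two}, the domain $W:=\{G<s\}$ contains the Lagrangian torus $L:=\Theta(\widehat K)$, whose actions form the group $A\ZZ$.

Let $\varphi:W\to Z(a')$ be a symplectic embedding. Since $W$ is an open ball, the closed form $\varphi^*\lambda-\lambda$ is exact. So the actions of $\varphi(L)$ also form the group $A\ZZ$. Theorem~\ref{thm:Sikorav} gives $a'\ge A>1-\e$.
\end{proof}

\appendix
\section{Appendix: how the gates work}

This appendix is informal and is not used in the proofs.

Consider the slice of $\{f<s\}$ at height $I$. Near $w_+$ it is given by $q_+<s-(I-1)$, and near $w_-$ by $q_-<s+(I-1)$. The passage across the first saddle is therefore open exactly when $I<1+s$, and the passage across the second exactly when $I>1-s$. For $s>0$ there is an interval of heights at which both are open. That interval may be very short, but by Lemma~\ref{lem:lift} an entire slice can be moved through both passages within it. For $s\le0$ there is no such height.

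In Section~\ref{sec:main} the two passages connect a block over $P_+$ with a block over $P_-$. The first block can be displaced with energy about 1 in the $z$-plane, and the second with energy about 1 in the $w$-plane. To do both at once, at the same cost, one arm of the V has to cross the translate of the other. We place the gates at that crossing. For $s\le0$ one arm then passes below height 1 and the other passes above it, so they miss each other.

The heights $1\pm s$ are the actions of two hyperbolic closed orbits which run in opposite directions. The jump occurs when these actions agree. At that level the two orbits, oriented by the flow, have total action zero, so the boundary is not of contact type. One action increases with $s$ and the other decreases, and this is why a perturbation can shift the jump but cannot remove it.

\end{document}
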